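\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{problem*}{Problem}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\harea}{h_{\mathrm{area}}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1.}\ }

\title{Anosov automorphisms of real K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
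We show that on a nonempty open set of real K3 surfaces of degree $(2,2,2)$,
the product of the three Vieta involutions is an Anosov diffeomorphism of the
whole real locus. The invariant area is therefore ergodic and has a positive
Lyapunov exponent, although the automorphism is not a Kummer example. We also
obtain examples over $\Q$ whose real locus is connected and whose real
dynamics is Bernoulli.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective K3 surface defined over $\R$, with
$X(\R)\neq\emptyset$. The nowhere vanishing holomorphic $2$-form $\Omega$ of
$X$ can be chosen real, and it then restricts to an area form on $X(\R)$.
Every real automorphism $f$ preserves the measure $|\Omega|$. We normalize this
measure to have mass one and call it the \emph{area}. We write $\harea(f)$ for
its metric entropy and $h_\R(f)$ for the topological entropy of $f$ on $X(\R)$.

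We call $f$ a \emph{Kummer example} if it is a factor of an affine automorphism
of a two-dimensional complex torus $A$ under a dominant meromorphic map
$A\dashrightarrow X$. This includes the Kummer examples of \cite{CD}. Their
dynamics is described by linear algebra. For other automorphisms, little is
known about the orbit of an area-typical point.

The standard test cases are the \emph{Wehler surfaces}. Let $\W\cong\R^{27}$ be
the space of real forms $P$ of degree $(2,2,2)$ on $(\PP^1)^3$, written in
affine coordinates $x,y,z$. When $X=\{P=0\}$ is smooth, it is a K3 surface.
Exchanging the two roots of $P$ in $x$, in $y$ or in $z$ defines three
involutions $\sigma_1,\sigma_2,\sigma_3$ of $X$, and hence an action of
$G=\Z/2*\Z/2*\Z/2$. Words conjugate into one of the subgroups
$\langle\sigma_i,\sigma_j\rangle$ preserve a genus one fibration and have zero
entropy. We call all other elements of $G$ \emph{loxodromic}.

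McMullen \cite{McM} plotted the real orbits of $\sigma_3\sigma_2\sigma_1$ for a
family of Wehler surfaces. For some parameters the pictures are dominated by
elliptic islands, and for others a chaotic region seems to fill the surface.
On the complex locus, the invariant volume is conjectured to have a positive
Lyapunov exponent whenever the topological entropy is positive
\cite[Conjecture 7.1]{Tos}. On the real locus, even the following existence
problem has, as far as we know, remained open.

\begin{problem*}
Is there an automorphism of a real K3 surface, other than a Kummer example, for
which the area has a positive Lyapunov exponent? Can the area be ergodic at the
same time?
\end{problem*}

Earlier results on a single real automorphism concern topological entropy or
regular motion. Moncet \cite{Mon} showed that $h_\R(f)$ can be an arbitrarily
small fraction of the entropy on $X(\C)$, and Cohen \cite{Coh} showed that it
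can be more than half of it. Cao \cite{Cao} found automorphisms of positive
complex entropy that act by rotations on a real locus made of two tori. The
ergodic theory of non-elementary \emph{groups} of automorphisms is much further
developed; see the survey of Cantat and Dujardin \cite{CDu}.

We answer both questions affirmatively. The hyperbolicity that we obtain is
uniform, and it survives every small real deformation of the Wehler surface.

\begin{mainthm*}
\leavevmode
\begin{enumerate}
\item For every loxodromic $w\in G$, there is a nonempty open set of smooth real
Wehler surfaces $X$ such that $X(\R)$ is a union of two tori, $w$ is an Anosov
diffeomorphism of $X(\R)$, and
\[
0<\harea(w)<h_\R(w).
\]
On these surfaces $w$ is not a Kummer example. The area is ergodic whenever
$\sigma_3$ occurs in $w$ an odd number of times, and in particular for
$w=\sigma_3\sigma_2\sigma_1$.
\item For every hyperbolic matrix $M\in\GL(2,\Z)$, there are a K3 surface $Y$
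and an automorphism $f$ of $Y$, both defined over $\Q$, such that $f$ is not a
Kummer example, $Y(\R)$ is a single torus, and $f|_{Y(\R)}$ is an Anosov
diffeomorphism topologically conjugate to a power of $M$. In particular, $f$ is
Bernoulli for the area.
\end{enumerate}
\end{mainthm*}

Our surfaces are small deformations of the surfaces $X_\tau=\{P_\tau=0\}$, where
$0<\tau<1$ and
\begin{equation}\label{eq:family}
P_\tau=2z(1+x^2)(1+y^2)-\tau\bigl[(1-x^2)(1-y^2)(1-z^2)-4xy(1+z^2)\bigr].
\end{equation}
For an arbitrary word we take $\tau$ small. For many words the range of $\tau$
is explicit, and one open set serves infinitely many words at once. Put
\[
a=\sigma_3\sigma_1,\qquad b=\sigma_3\sigma_2,
\]
and call a word \emph{positive} if it is a product of positive powers of $a$ and
$b$ in which both occur.

\begin{thm}\label{thm:explicit}
For each $0<\tau<1$ there is an open ball $B\subset\W$ centered at $P_\tau$ such
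that every positive word is Anosov on the real locus of every smooth surface in
$B$. For almost every surface in $B$, no positive word is a Kummer example. If
$\tau\le 3/5$, then $B$ can be chosen so that the conclusions of part
\textup{(1)} of the Main Theorem hold for $\sigma_3\sigma_2\sigma_1$ on every
smooth surface in $B$.
\end{thm}

The automorphisms $a$ and $b$ preserve the genus one fibrations given by $y$ and
by $x$. On our real loci these fibrations are transverse everywhere, so they
are the null directions of an indefinite quadratic form on the tangent bundle.
An exact computation shows that $a$ and $b$ shear in opposite senses at every
point, and this makes the form increase under positive words. The sign pattern
is the one found in linked twist maps \cite{BE} and in Penner's construction
\cite{Pen}. For Penner's matrices, Shin and Strenner \cite{SS} used an
increasing quadratic form to exclude eigenvalues other than $1$ on the unit
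circle. The use of such forms to prove hyperbolicity of nonlinear maps goes back
to Lewowicz \cite{Lew} and Wojtkowski \cite{Woj}.

The surface $X_\tau$ may be singular, but only at non-real points, so smoothing
it changes the real dynamics by a $C^1$-small amount. This device is also used
in \cite{Mon} and \cite{Cao}. Kummer examples are excluded by computing the
multiplier of one fixed point. For part (2), we divide by a symplectic
involution that exchanges the two tori.

Our results do not address the conjecture on the complex volume. They also leave
open the case of a spherical real locus, which is the one in McMullen's
pictures.

\begin{question}
Is there a real K3 surface whose real locus is a sphere, with an automorphism
for which the area is ergodic and has positive entropy?
\end{question}

\section{Proof of the Main Theorem}

\subsection{Wehler surfaces with two real tori}
Since $P\in\W$ has even degree in each variable, its sign at a real point is well
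defined. Let $\V\subset\W$ be the open set of forms such that
\begin{itemize}
\item $P(x,y,1)>0>P(x,y,-1)$ for all $(x,y)\in\PP^1(\R)^2$, and
\item $X=\{P=0\}$ contains no real line parallel to the $x$-axis or the $y$-axis.
\end{itemize}
We do not require $X(\C)$ to be smooth.

\heading{Coordinates}
Let $P\in\V$. For each real $(x,y)$, the equation $P=0$ has one simple root $z$
in $(-1,1)$ and one in $\PP^1(\R)\setminus[-1,1]$. Hence $X(\R)$ lies in the
smooth locus of $X$ and is the disjoint union of two analytic graphs over
$\PP^1(\R)^2$,
\[
T_+=X(\R)\cap\{|z|<1\},\qquad T_-=X(\R)\cap\{|z|>1\}.
\]
We identify each of them with $\T^2=(\R/2\pi\Z)^2$ by
\[
x=\tan(\alpha/2),\qquad y=\pm\tan(\beta/2)\quad\text{on }T_\pm .
\]
Note the sign in the second formula.

On each coordinate line through a point of $X(\R)$, the form $P$ restricts to a
nonzero binary quadratic form. Its second root is found by dividing by a linear
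factor. Therefore the $\sigma_i$ are well defined on $X(\R)=\T^2\times\{\pm\}$,
and they are jointly analytic in the point and in $P\in\V$. They preserve the
area, because they change the sign of
\[
\Omega=\frac{dx\wedge dy}{P_z}=\frac{dy\wedge dz}{P_x}=\frac{dz\wedge dx}{P_y}.
\]

The involutions $\sigma_1$ and $\sigma_2$ fix $z$, so they preserve each torus.
The first also fixes $\beta$, and the second fixes $\alpha$. The third involution
is $\sigma_3(\alpha,\beta,\pm)=(\alpha,-\beta,\mp)$. We may thus define functions
$p_1,q_1,p_2,q_2$ on $X(\R)$ by
\begin{equation}\label{eq:derivatives}
D\sigma_1=\begin{pmatrix}-p_1&-q_1\\0&1\end{pmatrix},\quad
D\sigma_2=\begin{pmatrix}1&0\\-q_2&-p_2\end{pmatrix},\quad
D\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}

\heading{The quadratic form $Q$}
Write the area as $\delta\,|d\alpha\wedge d\beta|$, with $\delta>0$. For a
tangent vector $\xi=\delta^{-1/2}(u\,\partial_\alpha+v\,\partial_\beta)$, set
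\[
Q(\xi)=uv,\qquad |\xi|^2=u^2+v^2 .
\]
The next lemma is a form of the criterion of Lewowicz \cite{Lew}.

\begin{lemma}\label{lem:form}
Let $P\in\V$ and $w\in G$. Suppose that at each point of $X(\R)$ the four entries
of $Dw$ are nonzero and have a common sign. Then $Q\circ Dw-Q$ is positive
definite, and $w$ is Anosov on $X(\R)$.
\end{lemma}

\begin{proof}
In the coordinates $(u,v)$, the derivative is $\pm(m_{ij})$ with all $m_{ij}>0$.
Its determinant is $\pm1$, since $w$ preserves the area. So the two products
$m_{11}m_{22}$ and $m_{12}m_{21}$ are $k$ and $k+1$ in some order, for some
$k>0$. It follows that
\[
Q(Dw\,\xi)-Q(\xi)=m_{11}m_{21}\,u^2+2k\,uv+m_{12}m_{22}\,v^2 .
\]
This form has positive diagonal coefficients and determinant $k(k+1)-k^2=k>0$.
Hence it is positive definite.

By compactness it is at least $\varepsilon|\xi|^2\ge\varepsilon|Q(\xi)|$ for some
$\varepsilon>0$. Thus $Dw$ sends the nonzero vectors of the cone $\{Q\ge0\}$ into
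its interior, and for such vectors
\[
|Dw^n\xi|^2\ge Q(Dw^n\xi)\ge\varepsilon(1+\varepsilon)^{n-1}|\xi|^2
\qquad(n\ge1).
\]
The same reasoning applies to $w^{-1}$ and $-Q$. The cone criterion
\cite[Section 6.4]{KH} shows that $w$ is Anosov.
\end{proof}

\begin{cor}\label{cor:signs}
Let $P\in\V$, and suppose that $p_1,q_1,p_2,q_2$ are positive on $X(\R)$. Then
every positive word is Anosov on $X(\R)$. If moreover $q_1>1$ and $q_2>1$
everywhere, then $\sigma_3\sigma_2\sigma_1$ is Anosov as well.
\end{cor}

\begin{proof}
By \eqref{eq:derivatives},
\[
Da=-\begin{pmatrix}p_1&q_1\\0&1\end{pmatrix},\qquad
Db=\begin{pmatrix}1&0\\q_2&p_2\end{pmatrix}.
\]
A product of such matrices in which both types occur has, up to sign, four
positive entries. Lemma \ref{lem:form} gives the first statement.

For the second, we have
\[
D(\sigma_3\sigma_2\sigma_1)
=-\begin{pmatrix}p_1&q_1\\p_1q_2&q_1q_2-p_2\end{pmatrix},
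\]
where $p_1,q_1$ are evaluated at a point $m$ and $p_2,q_2$ at $\sigma_1(m)$.
Differentiating $\sigma_2^2=\mathrm{id}$ gives $q_2/p_2=q_2\circ\sigma_2>1$.
Since also $q_1>1$, we get $q_1q_2-p_2>0$, and Lemma \ref{lem:form} applies
again.
\end{proof}

\subsection{The surfaces $X_\tau$}
Fix $0<\tau<1$, and consider the involution
\[
\iota(x,y,z)=(x,-y,-1/z)
\]
of $(\PP^1)^3$. From \eqref{eq:family} we get
$z^2P_\tau(x,-y,-1/z)=-P_\tau(x,y,z)$, so $\iota$ preserves $X_\tau$. Since
$\iota$ acts on each factor separately, it commutes with the $\sigma_i$ on every
Wehler surface that it preserves.

Substitute $x=\tan(\alpha/2)$ and $y=\tan(\beta/2)$. After division by
$(1+x^2)(1+y^2)$, the form $P_\tau$ becomes
\[
2z-\tau\bigl[(1-z^2)\cos\alpha\cos\beta-(1+z^2)\sin\alpha\sin\beta\bigr].
\]
At $z=\pm1$ this equals $\pm2+2\tau\sin\alpha\sin\beta$, so the first condition
in the definition of $\V$ holds.

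On $T_+$ we write $z=\tanh(\gamma/2)$, $S=\sinh\gamma$ and $C=\cosh\gamma$. The
equation of $T_+$ is then
\begin{equation}\label{eq:torus}
S+\tau C\sin\alpha\sin\beta-\tau\cos\alpha\cos\beta=0 .
\end{equation}
Define $R>0$ and $\varphi\in\R/2\pi\Z$, as functions of $(\beta,\gamma)$, by
\[
Re^{i\varphi}=\cos\beta+iC\sin\beta,\qquad\text{so that}\quad
R^2=1+S^2\sin^2\beta .
\]
Equation \eqref{eq:torus} reads
\begin{equation}\label{eq:cos}
S=\tau R\cos(\alpha+\varphi).
\end{equation}
Since $\tau R>0$, it does not hold identically in $\alpha$. So $T_+$ contains no
line parallel to the $x$-axis. The symmetries $x\leftrightarrow y$ and $\iota$
dispose of the remaining lines, and therefore $P_\tau\in\V$.

In our coordinates, $\iota(\alpha,\beta,\pm)=(\alpha,\beta,\mp)$. Hence each
$\sigma_i$ is given by the same map $s_i$ of $\T^2$ on both tori. By
\eqref{eq:cos},
\begin{equation}\label{eq:s1}
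s_1(\alpha,\beta)=\bigl(-\alpha-2\varphi(\beta,\gamma),\,\beta\bigr),
\end{equation}
where $\gamma=\gamma(\alpha,\beta)$ solves \eqref{eq:torus}. The map $s_2$ is
obtained by interchanging the roles of $\alpha$ and $\beta$, and
$s_3(\alpha,\beta)=(\alpha,-\beta)$.

\heading{The shear}
The derivative of the left side of \eqref{eq:torus} with respect to $\gamma$ is
\[
N=C+\tau S\sin\alpha\sin\beta>0 .
\]
We have $N^2-(S+\tau C\sin\alpha\sin\beta)^2=1-\tau^2\sin^2\alpha\sin^2\beta$.
Together with \eqref{eq:torus}, this gives
\begin{equation}\label{eq:N}
N^2=1+\tau^2(\cos^2\alpha\cos^2\beta-\sin^2\alpha\sin^2\beta).
\end{equation}

\begin{prop}\label{prop:shear}
On $X_\tau(\R)$ we have $p_1>0$ and
\[
q_1=\frac{2\,(1+S^2\cos^2\beta)}{N\,(1+S^2\sin^2\beta)}
\ \ge\ \frac{2(1-\tau^2)}{\sqrt{1+\tau^2}} .
\]
The same statements hold for $p_2$ and $q_2$, with $\alpha$ in place of $\beta$.
\end{prop}

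\begin{proof}
The function $p_1$ does not vanish, because $s_1$ is a diffeomorphism. On the
circle $\beta=0$ we have $\varphi=0$, and hence $p_1=1$. Since $\T^2$ is
connected, $p_1>0$.

By \eqref{eq:s1}, $q_1=2(\varphi_\beta+\varphi_\gamma\gamma_\beta)$, where
\[
\varphi_\beta=\frac{C}{R^2},\qquad
\varphi_\gamma=\frac{S\sin\beta\cos\beta}{R^2},\qquad
\gamma_\beta=-\frac{\tau(C\sin\alpha\cos\beta+\cos\alpha\sin\beta)}{N}.
\]
Therefore
\begin{align*}
\tfrac12R^2Nq_1
&=C(C+\tau S\sin\alpha\sin\beta)
 -\tau S\sin\beta\cos\beta\,(C\sin\alpha\cos\beta+\cos\alpha\sin\beta)\\
&=C^2+S\sin^2\beta\,(\tau C\sin\alpha\sin\beta-\tau\cos\alpha\cos\beta)\\
&=C^2-S^2\sin^2\beta\\
&=1+S^2\cos^2\beta,
\end{align*}
where the third line uses \eqref{eq:torus}. This proves the formula for $q_1$.

Since $R\le C$, equation \eqref{eq:cos} gives $|S|\le\tau C$. Hence
$R^2\le C^2\le1/(1-\tau^2)$. By \eqref{eq:N}, $N\le\sqrt{1+\tau^2}$, and the
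lower bound follows. The statements about $p_2$ and $q_2$ follow by symmetry.
\end{proof}

\heading{The linear model}
For $\mu\in\R$, the involutions
\[
L_1(\mu)=\begin{pmatrix}-1&-\mu\\0&1\end{pmatrix},\quad
L_2(\mu)=\begin{pmatrix}1&0\\-\mu&-1\end{pmatrix},\quad
L_3(\mu)=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
define a representation $w\mapsto L_w(\mu)$ of $G$. We write $L_w=L_w(2)$ and
\[
t_w(\mu)=\tr\bigl(L_w(\mu)^2\bigr).
\]
As elements of $\PGL(2,\Z)$, the matrices $L_1,L_2,L_3$ are the reflections of
the hyperbolic plane in the sides of the ideal triangle with vertices
$-1,0,\infty$. They generate a subgroup of finite index, isomorphic to $G$. An
element of this reflection group has positive translation length exactly when it
is not conjugate into the stabilizer of a vertex. So $L_w$ is a hyperbolic matrix
if and only if $w$ is loxodromic. In that case $t_w(2)>2$, and we denote the
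spectral radius of $L_w$ by $\lambda_w$.

The matrices $L_i(\mu)$ arise in two ways. First, the solution $\gamma$ of
\eqref{eq:torus} is analytic in $(\alpha,\beta,\tau)$ for $|\tau|<1$. At $\tau=0$
it vanishes, and then $\varphi=\beta$. By \eqref{eq:s1}, the maps $s_i$ form an
analytic family with
\begin{equation}\label{eq:limit}
s_i\longrightarrow L_i\quad\text{in the $C^1$ topology as }\tau\to0 .
\end{equation}
In particular, $s_i$ is homotopic to $L_i$ for all $0<\tau<1$.

Second, all three maps $s_i$ fix the point $o=(0,0)$. There $S=\tau$ and
$N=C=\sqrt{1+\tau^2}$, so Proposition \ref{prop:shear} and its proof give
\begin{equation}\label{eq:origin}
Ds_i(o)=L_i(\mu_\tau),\qquad \mu_\tau=2\sqrt{1+\tau^2}>2 .
\end{equation}
We regard $o$ as a point of $T_+$. For every $w\in G$ it is a fixed point of
$w^2$, and the trace of $Dw^2$ at $o$ is $t_w(\mu_\tau)$.

\begin{prop}\label{prop:model}
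In each of the following cases, $w$ is Anosov on $X_\tau(\R)$ and
$|t_w(\mu_\tau)|\neq t_w(2)$:
\begin{enumerate}
\item[(a)] $w$ is positive and $0<\tau<1$;
\item[(b)] $w=\sigma_3\sigma_2\sigma_1$ and $0<\tau\le3/5$;
\item[(c)] $w$ is loxodromic and $\tau>0$ is small enough, depending on $w$.
\end{enumerate}
\end{prop}

\begin{proof}
In cases (a) and (b), the Anosov property follows from Proposition
\ref{prop:shear} and Corollary \ref{cor:signs}. Indeed, for $\tau\le3/5$ the lower
bound for $q_1$ and $q_2$ is at least $32/(5\sqrt{34})>1$. In case (c) it follows
from \eqref{eq:limit}, because $L_w$ is Anosov and the Anosov property is
$C^1$-open.

We turn to the traces. We have
\[
L_a(\mu)=-\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\qquad
L_b(\mu)=\begin{pmatrix}1&0\\\mu&1\end{pmatrix}.
\]
In case (a), $t_w$ is therefore a nonconstant polynomial with nonnegative
coefficients. In case (b), $L_w(\mu)$ has trace $-\mu^2$ and determinant $-1$, so
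$t_w(\mu)=\mu^4+2$. In both cases $t_w(\mu_\tau)>t_w(2)$.

In case (c), the element $w^2$ has even length, so it lies in the subgroup
generated by $a$ and $b$. It is not conjugate to a power of $a$ or of $b$, since
$t_w(2)>2$. Hence it is conjugate to $a^{m_1}b^{n_1}\cdots a^{m_k}b^{n_k}$ with
$k\ge1$ and all exponents nonzero. The polynomial $t_w$ then has leading term
$\pm m_1n_1\cdots m_kn_k\,\mu^{2k}$, and so it is not constant. Thus $t_w(\mu)$ is
positive and different from $t_w(2)$ for all $\mu>2$ close enough to $2$.
\end{proof}

\subsection{Entropy and Kummer examples}
We use the following classical facts about a $C^2$ Anosov diffeomorphism $g$ of
$\T^2$ that preserves a smooth area.
\begin{enumerate}
\item[(F1)] The map $g$ is topologically conjugate to the linear automorphism
given by its action on homology (Franks and Manning; see
\cite[Section 18.6]{KH}).
\item[(F2)] Every H\"older potential has a unique equilibrium state, which is
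Bernoulli and has full support. Two H\"older potentials have the same
equilibrium state if and only if their difference is cohomologous to a constant.
The normalized area is the equilibrium state of $-\log\|Dg|_{E^u}\|$, and this
potential has pressure zero \cite[Chapter 4]{Bow}.
\item[(F3)] The entropy of an ergodic invariant probability measure is at most
its positive Lyapunov exponent \cite{Rue}. For the area, equality holds by (F2).
\end{enumerate}

\begin{lemma}\label{lem:kummer}
Let $f$ be an automorphism of a real K3 surface $X$. Suppose that $f^2$ restricts
to an Anosov diffeomorphism $g$ of a torus component $T$ of $X(\R)$, and that $g$
has a fixed point whose unstable multiplier has modulus different from
$e^{\htop(g)}$. Then
\[
0<\harea(g)<\htop(g),
\]
and $f$ is not a Kummer example.
\end{lemma}

\begin{proof}
The first inequality follows from (F3). If $\harea(g)=\htop(g)$, then the area of
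$T$ is also the equilibrium state of the zero potential. By (F2),
$\log\|Dg|_{E^u}\|$ is cohomologous to a constant, and comparing pressures shows
that the constant is $\htop(g)$. Evaluating at the fixed point gives a
contradiction.

Now suppose that a dominant meromorphic map $\pi\colon A\dashrightarrow X$
intertwines $f^2$ with an affine automorphism of $A$, whose linear part we call
$\Lambda$. Let $E\subset X$ be the union of the branch locus of $\pi$ and the
images of its points of indeterminacy and of its contracted curves. This is a
proper algebraic subset, invariant under $f^2$, and $\pi$ is a finite unramified
covering over $X\setminus E$. Since $T$ is Zariski dense in $X$, the set $E\cap T$
is a proper closed invariant subset of $T$.

The area of $T$ and the measure of maximal entropy of $g$ are ergodic and have
full support, so both give $E\cap T$ measure zero. For either measure, almost
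every orbit therefore returns infinitely often to some compact subset of
$X\setminus E$. Along these return times $n$, the ratio
$\|Dg^n\|/\|\Lambda^n\|$ is bounded away from $0$ and $\infty$. Hence the two
measures have the same positive Lyapunov exponent $\chi$, the logarithm of the
spectral radius of $\Lambda$. By (F3), $\htop(g)\le\chi=\harea(g)$, which
contradicts the first paragraph.
\end{proof}

\begin{cor}[First part of the Main Theorem]\label{cor:first}
Let $w$ and $\tau$ be as in Proposition \ref{prop:model}. There is an open ball
$B\subset\V$ centered at $P_\tau$ such that the conclusions of part \textup{(1)}
of the Main Theorem hold for every smooth surface in $B$, with
$h_\R(w)=\log\lambda_w$. The smooth surfaces form a dense open subset of $B$.
\end{cor}

\begin{proof}
The map $w$ of $\T^2\times\{\pm\}$ depends continuously on $P\in\V$ in the $C^1$
topology. Choose $B$ so small that $w$ is Anosov for all $P\in B$, and that the
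hyperbolic fixed point $o$ of $w^2$ persists, with trace different from
$\pm t_w(2)$. By Bertini's theorem, the singular surfaces lie in a proper
algebraic subset of $\W$. This gives the last statement.

Let $X$ be a smooth surface in $B$. The restriction of $w^2$ to each torus is
homotopic to $L_w^2$. By (F1), it has topological entropy $2\log\lambda_w$, and so
$h_\R(w)=\log\lambda_w$. At the continuation of $o$, the derivative of $w^2$ has
determinant $1$ and trace different from
$\pm t_w(2)=\pm(\lambda_w^2+\lambda_w^{-2})$. Its unstable multiplier therefore
has modulus different from $\lambda_w^2$, and Lemma \ref{lem:kummer} applies to
$T_+$. In particular, $w$ is not a Kummer example.

The number $2\harea(w)$ is a weighted average of the metric entropies of $w^2$ on
the two tori. Both lie in $(0,2\log\lambda_w]$, and the one on $T_+$ is strictly
less than $2\log\lambda_w$. Hence $0<\harea(w)<h_\R(w)$.

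Finally, $w^2$ is ergodic on each torus by (F2). If $\sigma_3$ occurs in $w$ an
odd number of times, then $w$ exchanges the tori, so it is ergodic on $X(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
By Proposition \ref{prop:shear} and compactness, the functions $p_i$ and $q_i$
remain positive for all $P$ in some ball $B\subset\V$ centered at $P_\tau$. By
Corollary \ref{cor:signs}, every positive word $w$ is Anosov for all $P\in B$.

Fix such a word. All fixed points of $w^2$ on $T_+$ are hyperbolic, so as $P$
varies they form a finite unramified analytic covering of $B$. Thus $o$ has an
analytic continuation over all of $B$. The trace of $Dw^2$ at this point is an
analytic function of $P$, and at $P_\tau$ it is different from $\pm t_w(2)$. It
therefore takes the values $\pm t_w(2)$ only on a set of measure zero. For the
remaining smooth surfaces, Lemma \ref{lem:kummer} shows, as above, that $w$ is
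not a Kummer example. There are countably many positive words, so the second
statement follows. The third is Corollary \ref{cor:first} in case (b).
\end{proof}

\subsection{Surfaces with connected real locus}
It remains to replace the two tori by one.

\begin{prop}[Second part of the Main Theorem]\label{prop:second}
For every loxodromic $w\in G$, there are a K3 surface $Y$ and an automorphism $f$
of $Y$, both defined over $\Q$, such that $f$ is not a Kummer example, $Y(\R)$ is
a torus, and $f|_{Y(\R)}$ is Anosov and topologically conjugate to $L_w$.
\end{prop}

\begin{proof}
Let $\W^-\subset\W$ be the subspace spanned by the products of $1$, $x$, $x^2$
with
\[
z,\qquad y^2z,\qquad 1-z^2,\qquad y^2(1-z^2),\qquad y(1+z^2).
\]
It contains $P_\tau$, and all of its members define $\iota$-invariant surfaces.
As quadratic forms on $\PP^1$, the pair $1,y^2$ has no common zero, and neither
does the pair $z,1-z^2$. So this linear system has no base points. The fixed locus
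of $\iota$ in $(\PP^1)^3$ consists of the four lines
$\PP^1\times\{0,\infty\}\times\{\pm i\}$. By Bertini's theorem, a general member
of the system is smooth and contains none of these lines.

Take $\tau$ and $B$ as in Corollary \ref{cor:first}, and choose such a member $X$
in $B\cap\W^-$ with rational coefficients. The fixed set of $\iota$ on $X$ is
finite and nonempty. At an isolated fixed point the derivative of $\iota$ is
$-\mathrm{id}$, so $\iota^*\Omega=\Omega$. The minimal resolution $Y$ of
$X/\iota$ is therefore a K3 surface \cite{Nik1}. It is defined over $\Q$, and
$\Omega$ descends to it. Since $\iota$ commutes with the $\sigma_i$, the word $w$
induces an automorphism $f$ of $Y$, also defined over $\Q$.

A real point of $X/\iota$ is the image of a point $m\in X(\C)$ with
$\overline m=m$ or $\overline m=\iota(m)$. The second equation requires
$\overline z=-1/z$, which has no solution in $\PP^1(\C)$. Moreover, $\iota$
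exchanges $T_+$ and $T_-$, so no singular point of $X/\iota$ is real. It follows
that
\[
Y(\R)=X(\R)/\iota\cong T_+ .
\]
The map $f|_{Y(\R)}$ is covered by the Anosov map $w|_{X(\R)}$, so it is Anosov.
It is homotopic to $L_w$, and hence topologically conjugate to $L_w$ by (F1). Its
square is analytically conjugate to $w^2|_{T_+}$, which has a fixed point as in
Lemma \ref{lem:kummer}. By that lemma, $f$ is not a Kummer example.
\end{proof}

The matrices $L_w$ form a subgroup of finite index in $\GL(2,\Z)$, so every
hyperbolic matrix $M$ has a positive power of the form $L_w$ with $w$ loxodromic.
The Bernoulli property follows from (F2). This completes the proof of the Main
Theorem.

\section{Remarks on the examples}

\heading{Topology of the real locus}
By the classification of Kharlamov and Nikulin \cite{Nik2}, a nonempty real locus
of a K3 surface is either a pair of tori, or a closed orientable surface together
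with some number of spheres. A closed orientable surface that carries an Anosov
diffeomorphism has a line field, and so it is a torus. An automorphism can
therefore be Anosov on the whole real locus only if that locus consists of one
torus or of two. The Main Theorem shows that both cases occur outside the Kummer
examples.

\heading{Three entropies}
On a general Wehler surface, $w=\sigma_3\sigma_2\sigma_1$ has entropy
$\log(9+4\sqrt5)$ on the complex locus \cite{Can}. The matrix $L_w$ has trace
$-4$ and determinant $-1$, so $\lambda_w=2+\sqrt5$. For a general surface near
$X_\tau$ with $\tau\le3/5$, we thus have
\[
0<\harea(w)<h_\R(w)=\log(2+\sqrt5)=\tfrac12\htop\bigl(w|_{X(\C)}\bigr).
\]
The ratio of real to complex topological entropy is $1/2$, as it is for linear
maps of real abelian surfaces \cite{Mon}. The difference shows up in the entropy
of the area.

\heading{Dependence on the word}
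In Proposition \ref{prop:model}(c), no single value of $\tau$ works for all
loxodromic words. To see this, consider the four points $(\pm\pi/2,\pm\pi/2)$.
They are permuted by the maps $s_i$. At each of them $|S|=\tau C$ and
$N^2=1-\tau^2$. Also $\varphi$ is constant on each circle $\beta=\pm\pi/2$, so
$p_1=1$ there, and likewise $p_2=1$. By Proposition \ref{prop:shear}, the
derivative of $s_i$ at these points is $L_i(\nu)$, where
$\nu=2\sqrt{1-\tau^2}<2$.

The matrix $L_1(\nu)L_2(\nu)$ is elliptic, with trace $\nu^2-2=2\cos\theta$ for
some $0<\theta<\pi$. For $w_k=b\,(\sigma_1\sigma_2)^k$ with $k\ge1$, we find
\[
\tr L_{w_k}(2)=2+4k,\qquad
\tr L_{w_k}(\nu)=2\cos k\theta+\nu^2\,\frac{\sin k\theta}{\sin\theta}.
\]
The first formula shows that $w_k$ is loxodromic. The second trace lies in
$[-2,2]$ for infinitely many $k$: take $k\theta\in2\pi\Z$ if $\theta/\pi$ is
rational, and otherwise use the density of the multiples of $\theta$ modulo
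$2\pi$. For these $k$, the word $w_k$ has a non-hyperbolic periodic point on
$X_\tau(\R)$.

\end{document}
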